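\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm,hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{assumption}[theorem]{Assumption}
\numberwithin{equation}{section}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\USp}{USp}
\DeclareMathOperator{\SU}{SU}
\DeclareMathOperator{\SO}{SO}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Proj}{Proj}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\mc}{\mathcal}
\newcommand{\mf}{\mathfrak}
\newcommand{\Sym}{\mathfrak{S}}
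\newcommand{\Alt}{\mathfrak{A}}
\newcommand{\eu}{\mathbf{e}}

\title[Symplectic resolutions of finite quotients]{Symplectic resolutions of finite quotients of vector spaces and complex tori}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We complete the classification of the finite groups $G\subset\Sp(V)$ for which $V/G$ has a symplectic resolution: none of the 45 four-dimensional quotients left open by Bellamy, Schmitt and Thiel has one. No projectivity hypothesis is needed, because we show that a conical symplectic singularity with a proper symplectic resolution also has a projective one. As an application, an irreducible holomorphic symplectic manifold that resolves a finite quotient of a complex torus is of $K3^{[n]}$ type or of generalized Kummer type.
\end{abstract}
\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

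\subsection{Symplectic resolutions and Poisson deformations}
We first fix the terminology for symplectic singularities \cite{Bea} and state the part of their deformation theory that we need. Varieties are complex, irreducible and separated.

\begin{definition}
A \emph{conical symplectic singularity} is a normal affine variety $X$ with a contracting $\CC^*$-action and a symplectic form $\omega$ of positive weight on $X^{\mathrm{reg}}$, such that $\omega$ extends to a regular form on a resolution of $X$. A \emph{proper symplectic resolution} is a proper birational morphism $\rho:Y\to X$ from a smooth variety on which $\omega$ extends to a symplectic form. If $\rho$ is projective, we simply call it a \emph{symplectic resolution}.
\end{definition}

By \cite{BCHM}, $X$ always has a \emph{$\QQ$-factorial terminalization}, that is, a projective crepant birational morphism $Y\to X$ with $Y$ terminal and $\QQ$-factorial.

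\begin{theorem}[{\cite{Nam10,Nam11}}]\label{namikawa}
Let $Y\to X$ be a $\QQ$-factorial terminalization and put $\mf h_X=H^2(Y^{\mathrm{reg}},\CC)$.
\begin{enumerate}
\item The universal graded Poisson deformation $\mc Y$ of $Y$ has base $\mf h_X$. That of $X$ has base $\mf h_X/W$, where $W$ is the Namikawa-Weyl group. Let $\mc X$ be its pullback to $\mf h_X$. There is a projective morphism $\mc Y\to\mc X$ which is birational on every fiber and an isomorphism on a general fiber.
\item The following are equivalent: $X$ has a symplectic resolution; $Y$ is smooth; some fiber $\mc X_\lambda$ is smooth. In this case $\mc Y\to\mf h_X$ is topologically trivial, the symplectic form on $\mc Y_\lambda$ has class $\lambda$, and $\mc Y_\lambda\to\mc X_\lambda$ is a symplectic resolution.
\end{enumerate}
\end{theorem}

\subsection{Symplectic quotient singularities}
Let $(V,\omega)$ be a symplectic vector space and $G\subset\Sp(V)$ a finite group. An element of $G$ is a \emph{reflection} if its fixed space, called its \emph{mirror}, has codimension 2. We call $G$ \emph{resolvable} if $V/G$ has a symplectic resolution.

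A resolvable group is generated by reflections \cite{Ver}. A group generated by reflections is a product of \emph{symplectically irreducible} groups (those with no proper nonzero invariant symplectic subspace) acting on mutually orthogonal subspaces. It is resolvable if and only if every factor is \cite{Kal03}.

\begin{example}\label{list}
The following symplectically irreducible groups are resolvable.
\begin{enumerate}
\item The symmetric group $\Sym_{n+1}$, acting on two copies of its $n$-dimensional reflection representation.
\item The wreath product $K\wr\Sym_n$, acting on $(\CC^2)^n$, for $1\neq K\subset\SL_2(\CC)$.
\item The complex reflection group $G_4$ of order 24, acting on $\CC^2\oplus(\CC^2)^*$ \cite{Bel09,LS}.
\item The group $Q_8\otimes D_8\subset \SU(2)\otimes\mathrm O(2)$ of order 32, acting on $\CC^2\otimes\CC^2$ \cite{BS13}.
\end{enumerate}
In (1) and (2) the resolutions come from Hilbert schemes of points.
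\end{example}

Let $\mf c(G)$ be the space of conjugation invariant functions on the set of reflections of $G$. For $c\in\mf c(G)$, Etingof and Ginzburg \cite{EG} defined the algebra
\[
H_c(G)=(TV\rtimes G)\Big/\Big([u,v]-\sum_s c(s)\omega_s(u,v)s\Big).
\]
Here $\omega_s$ equals $\omega$ on the image of $1-s$ and has the mirror of $s$ as its radical. The spectrum $Z_c(G)$ of the center of $H_c(G)$ is the \emph{Calogero-Moser space}. It is a Poisson deformation of $V/G$.

\subsection{Classification of resolvable groups}
Wu \cite{Wu} determined the Namikawa-Weyl groups of affinizations of smooth quiver varieties, a class containing the quotients by wreath products. Bellamy, R\"ohrle and Schmitt \cite{BRS} determined them for quotients by symplectic reflection groups. These results describe the base of the universal deformation. Here we decide, for every quotient singularity, whether that deformation has a smooth fiber. The problem goes back to \cite{Ver,EG,GK}, and the following cases are known.

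\begin{proposition}[{\cite{EG,Gor,GK,Bel09}}]\label{known complex}
Let $G\subset\GL(\mf l)$ be an irreducible complex reflection group, acting on $\mf l\oplus\mf l^*$. Then $G$ is resolvable if and only if it is $\Sym_{n+1}$, $(\ZZ/m)\wr\Sym_n$ or $G_4$.
\end{proposition}

\begin{proposition}[{\cite{BS16,BST22,BST23}}]\label{known high}
If $\dim V\ge6$ and $G$ is symplectically irreducible and resolvable, then $G$ is $\Sym_{n+1}$ or $K\wr\Sym_n$.
\end{proposition}

In dimension 4, the symplectically imprimitive groups in Cohen's list \cite{Coh} were treated by Bellamy and Schedler \cite{BS16} and by Yamagishi \cite{Yam}. Bellamy, Schmitt and Thiel \cite{BST22,BST23} reduced the problem to 45 primitive groups, which remained open. We settle these, and we remove the projectivity hypothesis.

\begin{theorem}\label{main}
For a finite group $G\subset\Sp(V)$ the following are equivalent.
\begin{enumerate}
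\item $V/G$ has a proper symplectic resolution.
\item $G$ is resolvable.
\item $Z_c(G)$ is smooth for some $c$.
\item $(V,G)$ is a product of pairs from Example~\ref{list} and a symplectic vector space with the trivial group.
\end{enumerate}
\end{theorem}

The equivalence of (2) and (3) is due to \cite{GK,Nam11}. Our proof of (2)$\Rightarrow$(4) takes Propositions~\ref{known complex} and~\ref{known high} as given. It treats all irreducible subgroups of $\Sp_4(\CC)$, without Cohen's tables and without a computer. The implication (1)$\Rightarrow$(2) is a special case of a general fact.

\begin{theorem}\label{proper}
A conical symplectic singularity with a proper symplectic resolution has a projective one.
\end{theorem}

One motivation for the classification is the hope of finding new compact hyperk\"ahler manifolds by the Kummer construction; see \cite{AW10,DW}. We show that the construction gives no new deformation types. Recall that a compact K\"ahler manifold is \emph{irreducible holomorphic symplectic} if it is simply connected and its holomorphic 2-forms are the multiples of a symplectic form.

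\begin{theorem}\label{torus}
Let a finite group $G$ act on a complex torus $A$ of dimension $2n$, and let $Y\to A/G$ be a resolution by a projective morphism. If $Y$ is an irreducible holomorphic symplectic manifold, then it is deformation equivalent to the Hilbert scheme of $n$ points on a K3 surface or to a generalized Kummer variety.
\end{theorem}

The group $G$ is not assumed to fix a point of $A$. The closest earlier result we know is \cite{BGMM}, which treats quotients of Hilbert schemes and generalized Kummer varieties by induced automorphisms.

The quotient by $Q_8\otimes D_8$ is a quiver variety \cite{BCRSW}, and the Namikawa-Weyl groups in Example~\ref{list} are known \cite{Bel16}. So Theorem~\ref{main} has the following consequence.

\begin{corollary}
If $G$ is resolvable, then up to a vector space factor $V/G$ is a product of Nakajima quiver varieties and copies of $\CC^4/G_4$. Its Namikawa-Weyl group is a product of Weyl groups of types $A$, $D$, $E$. In particular, the quiver varieties with Namikawa-Weyl group of type $B_n$ or $G_2$ in \cite{Wu} are not quotient singularities.
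\end{corollary}

\subsection{Structure of the paper}
Section~\ref{sec proper} proves Theorem~\ref{proper}. Section~\ref{sec more} collects facts on stabilizers and Calogero-Moser spaces. The next two sections give two new obstructions to resolvability. Section~\ref{sec small} treats groups with at most two classes of reflections, by birational geometry in the style of \cite{WW,AW14}. Section~\ref{sec subgeneric} deforms along general points of special subspaces of the parameter space, in the spirit of the subgeneric deformations of \cite{Wu}. Section~\ref{sec four} proves Theorem~\ref{main}, and Section~\ref{sec tori} proves Theorem~\ref{torus}.

\section{Proper symplectic resolutions}\label{sec proper}
In this section $X$ is a conical symplectic singularity with cone point $o$, and $\rho:Y\to X$ is a proper symplectic resolution. We cover $Y$ by pieces of projective models and show that the deformations of these pieces cover a general fiber of $\mc X$.

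\begin{lemma}\label{charts}
Every affine open subset $U\subset Y$ embeds, over $X$, as an open subset of a $\QQ$-factorial terminalization of $X$.
\end{lemma}
\begin{proof}
Let $Y'$ be a $\QQ$-factorial terminalization. The prime divisors on either $Y$ or $Y'$ are exactly the divisors of discrepancy $0$ over $X$. So $Y$ and $Y'$ are isomorphic in codimension 1. The complement of $U$ is a divisor $D$, and the ring $R=\bigoplus_kH^0(Y,kD)$ can be computed on $Y'$. By \cite[Corollary 1.3.2]{BCHM}, $R$ is finitely generated and $Y'\dashrightarrow\Proj R$ is a birational contraction. Hence $\Proj R\to X$ is crepant. The open subset of $\Proj R$ where the canonical section of $\mc O(D)$ is nonzero has coordinate ring $\bigcup_kH^0(Y,kD)=\CC[U]$. A $\QQ$-factorial terminalization of $\Proj R$ is an isomorphism over this smooth open subset.
\end{proof}

Choose a finite open cover $Y=\bigcup U_i$ and open embeddings $U_i\subset Y_i$ into $\QQ$-factorial terminalizations. Let $\mc Y_i$ be the universal deformation of $Y_i$. By \cite[Corollary 7 and Remark 10]{Nam15}, the $\mc Y_i$ are $\QQ$-factorial and isomorphic in codimension 1 over $\mc X$. By the same reference, the maps $\mc Y_i\to\mc X$, which may be twisted by $W$, can be chosen with the following property. If $\mc D$ is ample on $\mc Y_j$, then its strict transform on $\mc Y_i$ restricts to a class on $Y_i$ that lies in the ample cone of $Y_j$.

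\begin{lemma}\label{gluing}
If $y\in U_i\cap U_j$, then $\mc Y_i\dashrightarrow\mc Y_j$ is regular at $y\in Y_i$ and maps it to $y\in Y_j$.
\end{lemma}
\begin{proof}
Let $\mc D\subset\mc Y_j$ be an ample effective divisor missing $y$, with strict transform $\mc D'\subset\mc Y_i$. Let $X'\subset X$ be the union of the symplectic leaves of codimension at most 2. Over $X'$, both $Y_i$ and $Y_j$ are the minimal resolution of the transversal Kleinian singularities, and the preimages of $X\setminus X'$ contain no divisor.

Thus $\mc D'$ is ample on the fibers over $X'$, so it is relatively ample over a neighborhood of $X'$ in $\mc X$. Over this neighborhood $\mc Y_i\dashrightarrow\mc Y_j$ is an isomorphism. It follows that $\mc D'\cap Y_i$ is the strict transform of $\mc D\cap Y_j$, and so $y\notin\mc D'$. Now $\mc Y_j\setminus\mc D$ is affine, and its functions are regular on $\mc Y_i\setminus\mc D'$. Hence the map is regular at $y$. Its value there is $y$ by continuity.
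\end{proof}

\begin{proof}[Proof of Theorem~\ref{proper}]
Let $\mc V$ be the component of the fiber product of all the $\mc Y_i$ over $\mc X$ that dominates $\mc X$. Its fiber $\mc V_o$ over $o$ is projective, and it is connected because $\mc X$ is normal. Write $w_i\in Y_i$ for the image of $w\in\mc V_o$, and put
\[
P=\{(y,w)\in\rho^{-1}(o)\times\mc V_o \mid y\in U_i\text{ and }w_i=y\text{ for some }i\}.
\]
By Lemma~\ref{gluing}, $P\cap(U_j\times\mc V_o)$ is defined by the closed condition $w_j=y$. So $P$ is closed, hence complete. Its image in $\mc V_o$ is therefore closed. This image is the nonempty open set $\bigcup_i\{w\mid w_i\in U_i\}$, so it is all of $\mc V_o$.

Let $\lambda\in\mf h_X$ be general, so that $\mc Y_{i,\lambda}=\mc X_\lambda$ for all $i$. For $x\in\mc X_\lambda$, the limit $w=\lim_{t\to0}tx$ exists in $\mc V$ and lies in $\mc V_o$. Choose $i$ with $w_i\in U_i$. The flat morphism $\mc Y_i\to\mf h_X$ is smooth at $w_i$, hence at $tx$ for small $t$, hence at $x$. So $\mc X_\lambda$ is smooth, and Theorem~\ref{namikawa}(2) applies.
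\end{proof}

\section{More on quotient singularities}\label{sec more}
This section sets up the tools used later and reduces the classification to Assumption~\ref{standing}. We use freely that symplectic resolutions are semismall and have isotropic fibers \cite{Kal06}.

\subsection{Stabilizers}
The next lemma is a local form of a result of Kaledin \cite{Kal03}.

\begin{lemma}\label{local}
Let a finite group $F$ act faithfully and symplectically on a connected complex symplectic manifold $Z$. If $Z/F$ has a symplectic resolution, then $F_z\subset\Sp(T_zZ)$ is resolvable for every $z\in Z$.
\end{lemma}
\begin{proof}
Near the image of $z$, identify $Z/F$ with the quotient of a small ball in $T_zZ$ by $F_z$. This quotient is $\QQ$-factorial. So the resolution $\rho$ is there the blow-up of an ideal $\rho_*\mc O(-E)$, with $E$ exceptional. By semismallness, each component of $E$ lies over a mirror and belongs to the minimal resolution of the transversal Kleinian singularity. Hence the ideal is invariant under the circle of scalars, and is generated by homogeneous polynomials. Their blow-up in $T_zZ/F_z$ is smooth and crepant near the central fiber, and therefore everywhere.
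\end{proof}

\subsection{Calogero-Moser spaces}

\begin{proposition}\label{CM facts}
Let $G\subset\Sp(V)$ be finite.
\begin{enumerate}
\item \cite{EG,BG} The algebra $H_c(G)$ is finite over its center, whose associated graded algebra is $(SV)^G$. The smooth locus of $Z_c(G)$ is symplectic.
\item \cite{EG,BG} A point $z\in Z_c(G)$ is smooth if and only if it is the central character of a simple module of dimension $|G|$. In this case $H_c(G)/\mf m_zH_c(G)$ is the algebra of $|G|\times|G|$ matrices.
\item \cite{Bel16} If $G$ is resolvable, there is a linear isomorphism $\mf c(G)\cong\mf h_{V/G}$ which identifies the family $Z_c(G)$ with $\mc X$.
\item \cite{Los}, cf.\ \cite[Section 5]{Wu}. If the singular locus of $Z_c(G)$ has codimension 2, then the surface $Z_{c|_K}(K)$ is singular for the pointwise stabilizer $K\subset\SL_2(\CC)$ of some mirror.
\end{enumerate}
\end{proposition}

The use of normal subgroups in the next lemma follows \cite{BS16}.

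\begin{lemma}\label{normal}
Let $G$ be resolvable and $N\subset G$ normal. Let $Z$ be either $Z_c(N)$ for a $G$-invariant $c\in\mf c(N)$, or a $G$-equivariant symplectic resolution of $V/N$. Then the stabilizer in $G/N$ of every smooth point of $Z$ is resolvable. In particular, it is generated by reflections.
\end{lemma}
\begin{proof}
In the first case, extend $c$ by zero to $G$. The $G$-invariant part of the center of $H_c(N)$ is central in $H_c(G)$. Comparing associated graded algebras gives $Z/(G/N)=Z_c(G)$, which is a fiber of $\mc X$. In the second case, a $\QQ$-factorial terminalization of $Z/(G/N)$ is also one of $V/G$. In both cases $Z/(G/N)$ has a symplectic resolution by Theorem~\ref{namikawa}(2). Apply Lemma~\ref{local}.
\end{proof}

\subsection{Verma modules}\label{verma}
Let $V=\mf l\oplus\mf l^*$ with $\dim\mf l=2$, and let $N\subset\GL(\mf l)$ be finite. Grade $H=H_c(N)$ by putting $\mf l$, $N$, $\mf l^*$ in degrees $1$, $0$, $-1$. For an irreducible representation $\tau$ of $N$, with $\mf l^*$ acting by zero, put
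\[
\Delta(\tau)=H\otimes_{S\mf l^*\rtimes N}\tau=S\mf l\otimes\tau .
\]
A nonzero graded quotient of $\Delta(\tau)$ is generated by $\tau$. So its endomorphism algebra is nonnegatively graded, with $\CC$ in degree $0$. Let $B_\tau$ be the image of the center of $H$ in the endomorphism algebra of $\Delta(\tau)$. Its augmentation ideal $B_\tau^+$ defines a point $z_\tau\in Z_c(N)$.

Choose bases $x_i$ of $\mf l$ and $y_i$ of $\mf l^*$ with $\omega(y_i,x_j)=\delta_{ij}$. For a reflection $r$, put $\lambda_r=\det(r|_{\mf l})$. The defining relations show that the Euler element $\eu$ below is central. Letting it act on $\tau$ gives its value at $z_\tau$:
\begin{equation}\label{euler}
\eu=\sum_ix_iy_i+\sum_r\frac{c(r)}{1-\lambda_r}\,r,
\qquad
\eu(z_\tau)=\sum_r\frac{c(r)}{1-\lambda_r}\,\frac{\chi_\tau(r)}{\dim\tau}.
\end{equation}

The following lemma is a variant of the criterion of Gordon and Bellamy \cite{Gor,Bel09}.

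\begin{lemma}\label{verma lemma}
Suppose that $z_\tau$ is a smooth point.
\begin{enumerate}
\item The cotangent space at $z_\tau$ is $B_\tau^+/(B_\tau^+)^2$ plus its dual.
\item If $N$ contains the group $\mu_d$ of scalars, then $d^2\dim\tau\le|N|$.
\end{enumerate}
\end{lemma}
\begin{proof}
The cotangent space is a graded symplectic space of dimension 4, with a form of degree $0$. Its positive part has dimension at most 2 and surjects onto $B_\tau^+/(B_\tau^+)^2$. Since $\Delta(\tau)$ is finite over $B_\tau$, this ring has dimension 2. So $B_\tau$ is a polynomial ring in two variables, and (1) follows.

Let $a,b$ be the degrees of the variables. They are divisible by $d$, because conjugation by $\mu_d$ is trivial on the center. By Proposition~\ref{CM facts}(2), $\Delta(\tau)/B_\tau^+\Delta(\tau)$ is a sum of copies of a simple module of dimension $|N|$. Its endomorphism algebra is local, so there is only one copy. Thus $\Delta(\tau)$ has $|N|$ homogeneous generators over $B_\tau$. Comparing Hilbert series near $1$ gives $\dim\tau\le|N|/ab$.
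\end{proof}

\subsection{Subgroups of $\Sp_4$}\label{so5}
Suppose that $G$ is symplectically irreducible and generated by reflections, but that $V$ is a reducible representation. Then $G$ preserves a Lagrangian subspace, and Proposition~\ref{known complex} applies. In view of Proposition~\ref{known high}, it remains to study the following situation.

\begin{assumption}\label{standing}
The space $V$ has dimension 4. The group $G$ is resolvable, acts irreducibly on $V$, and lies in the compact symplectic group $\USp(4)$.
\end{assumption}

By Schur's lemma, such a group has no nonzero invariant quadratic form.

View $V$ as $\HH^2$. Conjugation on the space $\RR^5$ of traceless quaternionic Hermitian matrices gives a double cover $\USp(4)\to\SO(5)$. Let $\bar G$ be the image of $G$. We use the following standard facts.
\begin{itemize}
\item An element with eigenvalues $a^{\pm1},b^{\pm1}$ on $V$ has eigenvalues $1,(ab)^{\pm1},(a/b)^{\pm1}$ on $\RR^5$. For a reflection these are $1,a,a,a^{-1},a^{-1}$.
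\item The stabilizer of a line in $\RR^5$ is $\SU(2)\wr\Sym_2$, acting on $\CC^2\oplus\CC^2$.
\item The stabilizer of a plane is $\SU(2)\otimes\mathrm O(2)$, acting on $\CC^2\otimes\CC^2$. The element $g\otimes r$ acts on the orthogonal complement of the plane by $\det(r)\mathrm{Ad}(g)$.
\end{itemize}

\begin{proposition}[{see \cite{MZ}}]\label{irreducible SO5}
An irreducible finite subgroup of $\SO(5)$ is isomorphic to $\Alt_5$, $\Sym_5$, $\Alt_6$ or $\Sym_6$, or it is conjugate to a group of signed permutation matrices that contains a nontrivial diagonal matrix.
\end{proposition}

\section{Groups with at most two classes of reflections}\label{sec small}
In this section we show that a resolution with small Picard number forces $G$ to have an invariant of small degree.

\begin{theorem}\label{small rank}
Let $G\subset\Sp_4(\CC)$ be resolvable and contain $-1$.
\begin{enumerate}
\item If $G$ has one conjugacy class of reflections, it has a nonzero invariant of degree 2.
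\item If $G$ has two conjugacy classes of reflections, and their mirrors lie in different orbits, it has a nonzero invariant of degree 2 or 4.
\end{enumerate}
\end{theorem}

Throughout the section $G$ is as in (1) or (2) and has no quadratic invariant. Put $X=V/G$, and let $b\le2$ be the number of classes of reflections. A symplectic resolution $\rho:Y\to X$ has one exceptional prime divisor for each class, mapping onto the image of the mirror. Also $\Pic Y$ has rank $b$ \cite{Kal02}.

\subsection{The open cell}
Since $-1\in G$, we may halve the grading of $\CC[X]$. The resulting $\CC^*$-action lifts to $Y$, and $\omega$ has weight 1. Let $M$ be the fixed component whose Bia\l ynicki-Birula cell is open. It is projective and lies over the origin. The weights along $M$ are nonnegative, and $\omega$ pairs weight $w$ with weight $1-w$. So they are $0,0,1,1$, and the cell is a rank 2 vector bundle over the surface $M$. Contracting $\omega$ with the vector field of the action identifies the cell symplectically with $T^*M$.

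\begin{lemma}\label{cell}
We have $b=2$. For every symplectic resolution $Y$, the surface $M$ is $\PP^2$, and $Y\setminus T^*M$ contains exactly one prime divisor $D$. Every complete irreducible curve that meets $O:=T^*M\setminus M$ also meets $D$.
\end{lemma}
\begin{proof}
The surface $M$ is unirational, hence rational. As $T^*M$ has no nonconstant units, the number of prime divisors in $Y\setminus T^*M$ is $b-\operatorname{rank}\Pic M$. So $M$ is $\PP^2$ or a Hirzebruch surface. If there were no such divisor, a nonzero vector field on $M$ would give a function of weight 1 on $Y$. This would be a quadratic invariant of $G$. The first two assertions follow.

The functions on $T^*\PP^2$ extend to $Y\setminus D$ and separate the points of $O$. This gives the last assertion.
\end{proof}

This proves Theorem~\ref{small rank}(1). From now on we are in case (2). Let $E_1,E_2$ be the exceptional divisors. Distinct mirrors meet only at the origin, so
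\begin{equation}\label{intersection}
E_1\cap E_2\subset\rho^{-1}(0).
\end{equation}
We have $D\ne E_2$. Indeed, if $D=E_2$, then a $\rho$-contracted curve through a general point of $E_1$ meets $O$ but not $D$. Likewise $D\neq E_1$. So both $E_i$ meet $O$.

\subsection{Changing the resolution}
By \cite{WW}, the exceptional locus of a small contraction of a smooth symplectic fourfold is a disjoint union of Lagrangian planes, and its flop is the Mukai flop of these planes. Any two symplectic resolutions of $X$ are connected by a sequence of such flops.

The variety $O/\CC^*$ parametrizes pairs consisting of a point of $M$ and a line through it. So $O$ has two projections, to $M$ and to the dual plane $M^\vee$.

\begin{lemma}\label{independent}
The open set $O$ and its unordered pair of projections do not depend on the resolution.
\end{lemma}
\begin{proof}
Consider a flop $Y\dashrightarrow Y'$. The flopped planes are $\CC^*$-stable, so a plane that meets $T^*M$ also meets $M$. If $M$ is one of the planes, the flop replaces $T^*M$ by $T^*M^\vee$ and exchanges the two projections.

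Suppose that $M$ is not one of the planes. Then its strict transform $M'$ is the corresponding fixed component of $Y'$, and $M'\cong\PP^2$ by Lemma~\ref{cell}. Since $M$ and $M'$ have Picard number 1, neither contains a flopped curve. Suppose that a flopped plane $P$ meets $M$ at $y$. Then $y$ is an isolated fixed point of $P$, so $P$ is transversal to $M$ at $y$. But then $M'$ contains a line of $P^\vee$, a contradiction. So the flop does not change $T^*M$.
\end{proof}

\begin{lemma}\label{pullback}
Each $E_i\cap O$ is the preimage of an irreducible curve $C_i$ under one of the two projections.
\end{lemma}
\begin{proof}
Run the $E_i$-minimal model program over $X$. After some flops we reach a symplectic resolution $Y$ with an elementary contraction $\phi$ whose exceptional locus is $E_i$. We claim that $M\not\subset E_i$ on this resolution.

The irreducible variety $\phi(E_i)$ has dimension at most 2 and does not lie over the origin. If $M\subset E_i$, then $\dim\phi(M)\le1$, so $\phi$ contracts a curve in $M$. As $D\cap M=\emptyset$, the divisor $D$ has degree $0$ on all $\phi$-contracted curves. Such a curve through a general point of $E_i$ then meets $O$ and misses $D$, contrary to Lemma~\ref{cell}.

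Thus $E_i\cap T^*M$ is a $\CC^*$-stable prime divisor not containing the zero section. It is therefore the preimage of a curve in $M$. Now use Lemma~\ref{independent}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{small rank}(2)]
Let $f$ be a rational function whose divisor on $O$ is supported on $E_1\cup E_2$. On $X$ it can have a zero or a pole only along $\rho(D)$. So $f$ or $1/f$ is regular on $X$. Let $f_i$ be an equation of $C_i$. If $C_1$ and $C_2$ were in the same plane, $f_1^{\deg C_2}/f_2^{\deg C_1}$ would be such a function, nonconstant and of weight $0$. This is impossible. So we may assume that $C_1\subset M$ and $C_2\subset M^\vee$.

By \eqref{intersection}, the surface $E_1\cap E_2\cap O$ is isotropic. It is $\CC^*$-stable, so the tautological 1-form of $T^*M$ vanishes on it. It is also the cone over the set of pairs $x\in\ell$ with $x\in C_1$ and $\ell\in C_2$. Hence, for general $x\in C_1$, every line of $C_2$ through $x$ is tangent to $C_1$ at $x$.

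If $C_1$ is a line, it follows that the lines of $C_2$ pass through a fixed point of $C_1$, so $C_2$ is a line. Otherwise $C_2$ is the dual curve of $C_1$. A general tangent line then meets $C_1$ only at its point of tangency, where the multiplicity is 2. So $C_1$ and $C_2$ are conics.

In both cases $\deg C_1=\deg C_2=k\le2$. Identify $O$ with the set of rank one nilpotent matrices $x\otimes\ell$. Then $f=f_1(x)f_2(\ell)$ is a function of weight $k$ on $O$, with divisor $E_1+E_2$. Its inverse has negative weight, so $f$ is regular on $X$. It is an invariant of degree $2k$.
\end{proof}

\section{Subgeneric deformations}\label{sec subgeneric}
In this section we use parameters supported on a normal subgroup to study the groups that preserve a plane in $\RR^5$.

\subsection{Subgroups of index two}
Let $N\subset G\subset\Sp_4(\CC)$ with $[G:N]=2$. Let $\mf c_N\subset\mf c(G)$ be the subspace of functions supported on $N$.

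\begin{proposition}\label{index two}
Suppose that $G$ is resolvable. For $c\in\mf c_N$ outside a countable union of hyperplanes, $G/N$ fixes every singular point of $Z_c(N)$.
\end{proposition}
\begin{proof}
For $K\subset\SL_2(\CC)$, the surface $Z_c(K)$ is smooth exactly when $c$ avoids the root hyperplanes \cite[Theorem 0.4]{CBH}. The parameter $c=1$ avoids them, because $\sum_{g\neq1}g$ has negative trace on every nontrivial irreducible representation. So by Proposition~\ref{CM facts}(4) we may assume that $Z_c(N)$ has isolated singularities.

Fix a symplectic resolution $Y$ of $V/G$, and identify $\mf c(G)$ with $H^2(Y,\CC)$ by Proposition~\ref{CM facts}(3). We may also assume that every class in $H_2(Y,\ZZ)$ that vanishes on $c$ vanishes on all of $\mf c_N$.

Suppose that some singular point of $Z_c(N)$ is not fixed. Its image $z$ is an isolated singular point of $Z_c(G)$. The fiber of $\mc Y_c$ over $z$ contains a complete curve $C$. This fiber has complex codimension at least 2, so near it $C$ is homologous to a 2-cycle $\gamma$ that misses it. Thus $\gamma$ lies in the smooth locus of $Z_c(G)$. Transport $\gamma$ to the smooth loci of the nearby fibers $Z_{c'}(G)$. By Theorem~\ref{namikawa}(2),
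\[
\int_\gamma\omega_{c'}=\langle c',C\rangle .
\]

Let $\varepsilon$ be the nontrivial character of $G/N$. The formulas $v\mapsto v$ and $g\mapsto\varepsilon(g)g$ define isomorphisms $H_{c'}(G)\cong H_{\varepsilon c'}(G)$. They induce a Poisson involution of the family of Calogero-Moser spaces. It is the identity on $Z_c(G)$, whose coordinate ring lies in $H_c(N)$. Therefore the linear function $\langle c',C\rangle$ is invariant under $c'\mapsto\varepsilon c'$, and so it vanishes on the parameters supported outside $N$.

This function also vanishes at $c$, because $C$ is a complex curve. Hence it vanishes on $\mf c_N$. So $C$ is homologically trivial, which is impossible on the quasi-projective variety $\mc Y_c$.
\end{proof}

\subsection{The dihedral subgroup}\label{dihedral}
For the rest of the section, $G$ satisfies Assumption~\ref{standing} and lies in $\SU(2)\otimes\mathrm O(2)$. We identify an element of $\SO(2)$ with one of its eigenvalues $\xi^{\pm1}$.

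The group $\SU(2)\otimes\SO(2)$ acts reducibly on $V$. So its intersection $G_0$ with $G$ has index 2 in $G$, and $G\setminus G_0$ contains a reflection. By its eigenvalues, this reflection has the form $1\otimes s$. Hence
\[
D=G\cap(1\otimes\mathrm O(2))=\mu_d\rtimes\langle s\rangle
\]
is a normal dihedral subgroup, of some order $2d\ge2$. The quotient $\Gamma=G/D=G_0/\mu_d$ is a subgroup of $\SO(3)$. If $g\otimes\xi\in G_0$, then its commutator with $s$ shows that $\xi^{2d}=1$. The subgroup $D$ is also used in \cite{BST22}; for the action of $\SL_2$ on its Calogero-Moser space, see \cite{BBFJLS}.

\begin{lemma}\label{torus lemma}
Choose any unitary basis $e_1,e_2$ of the first factor $\CC^2$. Let $T$ be the torus of all elements $\operatorname{diag}(\zeta,\zeta^{-1})\otimes\xi$. Then the cyclic group $(G\cap T)/\mu_d$ is generated by classes of elements with $(\zeta\xi)^d=1$. Each such class contains the identity or a reflection of $V$.
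\end{lemma}
\begin{proof}
Apply Section~\ref{verma} with $N=D$, $\mf l=e_1\otimes\CC^2$, $c=1$ and $\tau$ trivial, and write $z=z_\tau$. The algebra $(S\mf l)^D$ is central \cite[Proposition 4.15]{EG}, so it equals $B_\tau$. Thus $\Delta(\tau)/B_\tau^+\Delta(\tau)$ is the coinvariant algebra, which affords the regular representation of $D$.

By \eqref{euler}, $\eu(z)=d/2$. On a vector killed by $\mf l^*$, the element $\eu$ acts as half the sum of the $d$ reflections of $D$. So in the coinvariant algebra any such vector is $D$-invariant, and hence has degree $0$. The module is therefore simple, and $z$ is smooth by Proposition~\ref{CM facts}(2).

Next we find the stabilizer of $z$. Here $\eu=\frac12\sum(x_iy_i+y_ix_i)$. Its translates under $\SL_2\otimes1$ span a copy of $\mf{sl}_2$ in the center of $H_1(D)$, on which $g\otimes r\in G$ acts by $\mathrm{Ad}(g)$. Evaluation at $z$ is a nonzero functional of weight $0$ on this $\mf{sl}_2$. So if $g\otimes r$ fixes $z$, then $g$ is diagonal. Conversely, if $g$ is diagonal, then $g\otimes r$ preserves $\mf l$ and $\mf l^*$, and so it fixes $z$. Thus the stabilizer of $z$ in $G/D$ is $(G\cap T)/\mu_d$.

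Let $u,v\in\mf l$ be eigenvectors of $\SO(2)$ exchanged by $s$. Then $B_\tau=\CC[uv,u^d+v^d]$. By Lemma~\ref{verma lemma}(1), an element of $G\cap T$ acts on the tangent space at $z$ with eigenvalues $\zeta^{\pm2}$ and $(\zeta\xi)^{\pm d}$. A nontrivial class has $\zeta^2\ne1$, so it acts as a reflection only if $(\zeta\xi)^d=1$. Lemma~\ref{normal} now gives the first assertion. For the second, multiply by an element of $\mu_d$ to arrange that $\zeta\xi=1$.
\end{proof}

\subsection{Polyhedral groups}

\begin{theorem}\label{polyhedral}
In the situation of Section~\ref{dihedral}, the group $\Gamma$ is not $\Alt_4$, $\Sym_4$ or $\Alt_5$.
\end{theorem}
\begin{proof}
Suppose that it is.

\emph{Step 1. The order of $\Gamma$ divides $d$.} Lifts to $G_0$ of two generators of a Klein four-group in $\Gamma$ anticommute. So $-1\in G$ and $d$ is even. Therefore $g\otimes\xi\mapsto\xi^d$ defines a character $\eta:\Gamma\to\{\pm1\}$.

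The groups $(G\cap T)/\mu_d$ include all maximal cyclic subgroups of $\Gamma$. These have order 2, 3, 4 or 5, so each of their generating sets contains a generator. By Lemma~\ref{torus lemma},
\[
\zeta^d=\eta(\bar g)
\]
whenever $\bar g\in\Gamma$ has a lift $g\in\SU(2)$ with eigenvalues $\zeta^{\pm1}$. In particular, $\eta$ takes the same value $i^d$ on all involutions. A Klein four-group shows that this value is $1$. Since $\Gamma$ is generated by elements of orders 2 and 3, the character $\eta$ is trivial.

So $d$ is divisible by the exponent of the preimage of $\Gamma$ in $\SU(2)$. This exponent is 12, 24 or 60 respectively, which is $|\Gamma|$. We also see that $G_0$ contains reflections of order 3.

\emph{Step 2. Two singular points.} Apply Section~\ref{verma} with $N=G_0$, taking for $\mf l$ an eigenspace of $\SO(2)$ in $V$. Then $\mu_d$ consists of scalars, and $|N|=d|\Gamma|\le d^2$. The representations $\tau_j=\mf l\otimes\det^j$, $j=0,1$, are irreducible of dimension 2. By Lemma~\ref{verma lemma}(2), the points $z_{\tau_0}$ and $z_{\tau_1}$ are singular for every $c$. By \eqref{euler},
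\[
\eu(z_{\tau_0})-\eu(z_{\tau_1})=\frac12\sum_rc(r)(1+\lambda_r).
\]
This linear function on $\mf c_N$ is nonzero, since it is positive on the indicator function of the reflections of order 3.

\emph{Step 3. They are not both fixed.} The element $s$ exchanges $\mf l$ and $\mf l^*$, so it negates the leading term of $\eu$. Hence $s(\eu)+\eu$ is a central element of filtration degree less than 2, that is, a scalar. It follows that $\eu$ is constant on the fixed locus of $G/N$ in $Z_c(N)$. For very general $c\in\mf c_N$, Step 2 now contradicts Proposition~\ref{index two}.
\end{proof}

\section{The classification in dimension four}\label{sec four}
In this section $G$ satisfies Assumption~\ref{standing}. We go through the possibilities for the action of $\bar G$ on $\RR^5$.

\subsection{Groups preserving a line}
For the groups in Cohen's list, the next statement is due to \cite{BS16,Yam}. We give a direct proof.

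\begin{proposition}\label{line}
If $\bar G$ preserves a line, then $G$ is conjugate to some $K\wr\Sym_2$ or to $Q_8\otimes D_8$.
\end{proposition}
\begin{proof}
The group $G$ preserves a decomposition $V=V_1\oplus V_2$ into symplectic planes, and some reflection $\sigma\in G$ exchanges them. Use $\sigma$ to identify both planes with $\CC^2$. Let $G'=G\cap(\SL_2\times\SL_2)$, let $K$ be its image under either projection, and let $H=\{h\mid(h,1)\in G\}$. Both projections identify $F=G'/(H\times H)$ with $K/H$. If $F=1$, then $G=K\wr\Sym_2$. So assume that $F\ne1$.

\emph{Case 1: $H\neq1$.} Let $S$ be the minimal resolution of $\CC^2/H$, with the $\CC^*$-action induced by scalars. Let $M\subset S$ be the fixed component with open cell. It is a point with weights $1,1$, or a rational curve with weights $0,2$. Every element of $K/H$ has a fixed point on $M$.

Let $(\gamma,\gamma')\in F$ be nontrivial, and let $p\in S^\gamma$ and $p'\in S^{\gamma'}$. By Lemma~\ref{normal}, the stabilizer of $(p,p')$ in $F\rtimes\langle\sigma\rangle$ is generated by reflections. Nontrivial elements of $F$ have isolated fixed points, so these reflections are involutions exchanging the two factors. Hence $p$ and $p'$ lie in the same $K/H$-orbit. Choosing $p'\in M$, we get $S^\gamma\subset M$.

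Let $L$ be an eigenline of some $k\in K\setminus H$. The corresponding $\CC^*$-orbit in $S$ has a limit fixed by $k$, so the orbit lies in the open cell. Therefore
\begin{equation}\label{small stabilizer}
\text{the stabilizer of $L$ in $H$ has order at most 2.}
\end{equation}
If $-1\notin H$, then $H$ is cyclic of odd order, and $K$ is cyclic or contains $-1$. Either possibility contradicts \eqref{small stabilizer}. So $-1\in H$. Then $M$ is the curve $\PP(\CC^2)/H$, and $K/H$ acts faithfully on it.

Each reflection fixing $(p,p')$ has determinant $-1$ on $T_pM\oplus T_{p'}M$. The element $(\gamma,\gamma')$ is a product of an even number of them, so its determinant there is $1$. This holds for both fixed points $p'$ of $\gamma'$ on $M$, at which $\gamma'$ has inverse derivatives. Hence $\gamma^2=1$. The two fixed points of $\gamma$ lie in one orbit, so $K/H$ is a Klein four-group. Moreover $\gamma'=\gamma$, since $p$ and $p'$ lie in one orbit.

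By \eqref{small stabilizer}, $K/H$ permutes the branch points of $\PP(\CC^2)\to M$ freely. There are at most three of them, so there are none. Thus $H=\{\pm1\}$, $K=Q_8$ and $G'=\{(k,\pm k)\}$. This means that $G=Q_8\otimes D_8$.

\emph{Case 2: $H=1$.} Now $G'\cong K$ contains no reflection. Since $V$ is irreducible, $V_1$ and $V_2$ are nonisomorphic irreducible representations of $K$, both faithful and of determinant 1. So $K$ is binary octahedral, binary icosahedral, or binary dihedral of order greater than 8.

If $K$ is binary octahedral, then $V_1\cong V_2$ as representations of the binary tetrahedral group $[K,K]$. The fixed space of $[K,K]$ in $\RR^5$ is then a plane, which $G$ preserves, and $\Gamma\supset\Alt_4$. This contradicts Theorem~\ref{polyhedral}.

If $K$ is binary icosahedral, then $\sigma$ acts on it by an outer automorphism, so $\bar G\cong\Sym_5$. All reflections lie over transpositions. Choose a conjugate $\sigma'$ of $\sigma$ lying over a disjoint transposition. Then $\sigma\sigma'\in K$ has square $-1$, so $\sigma'\sigma\sigma'=-\sigma$. Thus $G$ has one class of reflections, contrary to Theorem~\ref{small rank}(1).

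If $K$ is binary dihedral, let $C$ be its cyclic subgroup of index 2. A generator of $C$ has four distinct eigenvalues on $V$. So its centralizer in $\USp(4)$ is a maximal torus $T$, normalized by $G$, and $G\cap T=C$. Let $\pm\epsilon_i$ be the weights of $T$ on $V_i$. Elements of $K\setminus C$ negate all weights, and $\sigma$ is an involution sending $\epsilon_1$ to $\pm\epsilon_2$. So $G$ and $T$ preserve the plane in $\RR^5$ with weights $\pm(\epsilon_1+\epsilon_2)$. As $C$ contains no reflection, Lemma~\ref{torus lemma} gives $C=\mu_d$. But an element of $\mu_d$ has at most two eigenvalues, a contradiction.
\end{proof}

\subsection{Groups acting irreducibly on $\RR^5$}
We note first that $\Alt_5$ and the Frobenius group of order 20 do not embed in $\Sp_4(\CC)$. Indeed, a faithful representation of either group has an irreducible constituent of real type and dimension at least 3. Such a constituent occurs with even multiplicity in a symplectic representation.

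\begin{proposition}\label{irreducible}
The group $\bar G$ acts reducibly on $\RR^5$.
\end{proposition}
\begin{proof}
Otherwise we are in one of the two cases of Proposition~\ref{irreducible SO5}.

\emph{Case 1: $\bar G$ is $\Alt_5$, $\Sym_5$, $\Alt_6$ or $\Sym_6$.} By the preceding remark, $-1\in G$. Up to automorphisms, each of these groups has one irreducible 5-dimensional representation of determinant 1. So we may regard $\bar G$ as a 2-transitive subgroup of $\Sym_6$, acting by the standard representation tensored with the sign. In this representation, the nontrivial elements with eigenvalues $1,a,a,a^{-1},a^{-1}$ are the transpositions and the elements of cycle type $3^2$. Both lifts of a transposition are reflections, and exactly one lift of an element of type $3^2$ is.

If $\bar G\ne\Sym_6$, then $\bar G$ contains no transposition and has one class of type $3^2$. This contradicts Theorem~\ref{small rank}(1).

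Let $\bar G=\Sym_6$. Disjoint transpositions fix orthogonal lines in $\RR^5$, so their lifts anticommute. Hence the two lifts of a transposition are conjugate, and $G$ has two classes of reflections, of orders 2 and 3. They share no mirror, since there is no reflection of order 6. By Theorem~\ref{small rank}(2), $G$ has a quartic invariant. However, for suitable lifts $g$ of the elements of $\Alt_6$ we have the following table.
\begin{center}
\begin{tabular}{|c|c|c|c|}
\hline
cycle type & number & $\det(1-tg)$ & trace on $S^4V$\\ \hline
$1^6$ & $1$ & $(1-t)^4$ & $35$\\
$2^21^2$ & $45$ & $(1+t^2)^2$ & $3$\\
$3\,1^3$ & $40$ & $(1+t+t^2)^2$ & $-4$\\
$3^2$ & $40$ & $(1-t)(1-t^3)$ & $2$\\
$4\,2$ & $90$ & $1+t^4$ & $-1$\\
$5\,1$ & $144$ & $(1-t^5)/(1-t)$ & $0$\\ \hline
\end{tabular}
\end{center}
Since $35+135-160+80-90=0$, there is no quartic invariant.

\emph{Case 2: $\bar G$ is a group of signed permutations with a nontrivial diagonal element.} Its image in $\Sym_5$ is transitive, so it contains a 5-cycle $\gamma$. This acts irreducibly on the group $(\ZZ/2)^4$ of diagonal matrices in $\SO(5)$. So $\bar G$ contains that whole group. Lifts of its elements do not all commute, so $G$ contains its full preimage $N\cong Q_8\otimes D_8$. We have $G/N\subset\Sym_5$.

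The group $N$ has five classes of reflections. By \cite{BS13}, $Z_c(N)$ is smooth unless some $c_i=0$ or $\pm c_1\pm\dots\pm c_5=0$. So $Z=Z_1(N)$ is smooth. It is diffeomorphic to a resolution of $V/N$, and its Euler characteristic is the number 17 of conjugacy classes of $N$ \cite{Kal02}. Therefore $\gamma$ fixes a point $z\in Z$.

By Lemma~\ref{normal}, the stabilizer of $z$ is a resolvable subgroup of $\Sp_4(\CC)$. A subgroup of $\Sym_5$ that contains $\gamma$ and embeds in $\Sp_4(\CC)$ is cyclic or dihedral of order 10. A faithful 4-dimensional symplectic representation of the latter is twice a reflection representation, which Proposition~\ref{known complex} excludes.

So the stabilizer is $\langle\gamma\rangle$, and $\gamma$ acts on $T_zZ$ as a reflection. Then $Z^\gamma$ contains a surface. Passing to associated graded algebras, so does $(V/N)^\gamma$. Hence the coset $\gamma N$ contains a reflection. But a signed 5-cycle has five distinct eigenvalues on $\RR^5$, a contradiction.
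\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
Conditions (1) and (2) are equivalent by Theorem~\ref{proper}, and (2) and (3) are equivalent by \cite{GK,Nam11}. Example~\ref{list} gives (4)$\Rightarrow$(2).

For (2)$\Rightarrow$(4), we may make Assumption~\ref{standing}, as explained in Section~\ref{so5}. By Proposition~\ref{irreducible}, $\bar G$ preserves a line or a plane. If it preserves a plane and no line, it acts irreducibly on the orthogonal complement. Then $\Gamma$ is $\Alt_4$, $\Sym_4$ or $\Alt_5$, contrary to Theorem~\ref{polyhedral}. So $\bar G$ preserves a line, and Proposition~\ref{line} finishes the proof.
\end{proof}

\section{Quotients of complex tori}\label{sec tori}
In this section we prove Theorem~\ref{torus}. We may assume that $n\ge2$. Bimeromorphic irreducible holomorphic symplectic manifolds are deformation equivalent \cite{Huy}, so it suffices to identify $A/G$ bimeromorphically.

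\subsection{Mirrors and roots}
Write $A/G=V/\widetilde G$, where $\widetilde G$ is a discrete group of affine transformations of the universal cover $V$. We may replace $G$ by the group of linear parts of $\widetilde G$, and $A$ by $V/\Lambda$, where $\Lambda\subset\widetilde G$ is the subgroup of translations. The symplectic form of $Y$ pulls back to a constant $G$-invariant symplectic form on $V$. So we may regard $G$ as a unitary group on $V=\HH^n$.

By Lemma~\ref{local}, all point stabilizers in $\widetilde G$ are as in Theorem~\ref{main}(4). Since $Y$ is simply connected, so is $V/\widetilde G$. By \cite{Arm}, $\widetilde G$ is generated by point stabilizers, and hence by affine reflections. Invariant 2-forms on $A$ extend to $Y$, so $G$ is symplectically irreducible.

A mirror now means the fixed affine subspace of a reflection in $\widetilde G$. Its \emph{order} is the order of its pointwise stabilizer, and its \emph{root} is the quaternionic line orthogonal to it. Let $R$ be the set of roots. Mirrors with linearly independent roots have a common point, so Theorem~\ref{main} restricts their orders and the angles between them.

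Call a set of roots \emph{connected} if it is not the union of two mutually orthogonal nonempty subsets. By irreducibility, any connected independent set of roots extends to a connected basis of $V$. Mirrors whose roots form such a basis meet in a point whose stabilizer is one of the groups in Example~\ref{list}. A \emph{frame} is a set of $n$ mutually orthogonal roots permuted by $G$.

\begin{proposition}\label{frame}
Either $G=\Sym_{n+1}$ and it fixes a point of $A$, or $R$ contains a frame.
\end{proposition}
\begin{proof}
\emph{Case 1: $n=2$.} Identify a quaternionic line with the unit vector in $\RR^5$ that has it as $+1$ eigenspace. Lines at angle $\theta$ give vectors with inner product $\cos2\theta$. The reflection of order 2 with root $u$ acts by $v\mapsto2(u,v)u-v$.

Suppose that some stabilizer is $G_4$. Its four mirrors have order 3. Their roots $v_i$ have pairwise inner products $-1/3$, so $\sum v_i=0$. By Theorem~\ref{main}, any root $u\ne v_i$ satisfies $(u,v_i)\in\{-1,-1/3,0\}$, and if $(u,v_i)=0$ then the mirrors with root $u$ have order 2. A fifth root would thus be orthogonal to all $v_i$ in $\RR^5$. Its reflection would give $-v_1\in R$, which is impossible as $(-v_1,v_2)>0$.

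So $R=\{v_1,\dots,v_4\}$, and every mirror belongs to a stabilizer of type $G_4$. The linear part of a reflection is determined by its root and its action on the other roots. Hence $G=G_4$. The element $-1$ has 256 fixed points on $A$. Their stabilizers are generated by reflections, so they all equal $G$. But an element of order 4 has only 16 fixed points. Thus $G_4$ does not occur.

Suppose next that some mirror, with root $v$, has order at least 3. Every other root is then $-v$, or is orthogonal to $v$ in $\RR^5$ with mirrors of order 2. The latter kind occurs by irreducibility, so $\{\pm v\}$ is a frame.

Suppose finally that all mirrors have order 2. The symplectically irreducible stabilizers are then $\Sym_3$, $(\ZZ/2)\wr\Sym_2$ or $Q_8\otimes D_8$. So distinct roots have inner product $-1$, $-1/2$ or $0$. If $-1/2$ occurs, three roots have sum zero. As above, there is no further root, and $G=\Sym_3$. Otherwise each pair $\{\pm v\}$ with $v\in R$ is a frame.

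\emph{Case 2: $n\ge3$, and no stabilizer is a wreath product $K\wr\Sym_n$.} Every connected independent set of roots then lies in a root system of type $A_n$. Use a stabilizer $\Sym_{n+1}$ to write $V=\{x\in\HH^{n+1}\mid\sum x_i=0\}$. Suppose that $x$ spans a further root, with $|x|^2=2$. Then $|x_i-x_j|\in\{0,1\}$ for all $i,j$.

If $x_i,x_j,x_k$ are distinct, then $x$ is orthogonal to no root of the corresponding subsystem $A_2$. Its projection to their span has squared length 1, so $x$ is not in that span. This cannot happen in type $A$.

So the $x_i$ take two values, with multiplicities $a$ and $b$, and $ab/(a+b)=2$. Thus $a,b\ge3$. There are then three mutually orthogonal roots of $\Sym_{n+1}$, none orthogonal to $x$. The projection of $x$ to their span has squared length $3/2$, so the four roots are independent. This cannot happen in type $A$ either. Hence $G=\Sym_{n+1}$.

\emph{Case 3: $n\ge3$, and some stabilizer is $K\wr\Sym_n$.} Take its fixed point as the origin, and let $L_1,\dots,L_n\in R$ be the coordinate lines. Consider a mirror whose root is neither equal nor orthogonal to $L_i$. It meets $L_i$ in a point whose stabilizer $P$ is symplectically irreducible and contains $K\wr\Sym_{n-1}$. Since $P$ has roots at angle $\pi/4$, it is a wreath product.

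In a wreath product, two roots at angle $\pi/4$ span a coordinate plane. So each $L_j\oplus L_k$ with $j,k\neq i$ is a coordinate plane of $P$, and $L_i$ is a coordinate line of $P$. Therefore our mirror has order 2, and its root makes the angle $\pi/4$ with $L_i$.

This holds for every $L_i$ not orthogonal to the root. So there are exactly two such lines, and the reflection exchanges them. Hence $\{L_1,\dots,L_n\}$ is a frame.
\end{proof}

\subsection{Proof of Theorem~\ref{torus}}
Suppose first that $\widetilde G=\Lambda\rtimes\Sym_{n+1}$. Since $\widetilde G$ is generated by reflections, $\Lambda$ is generated by its intersections with the roots. So it is the tensor product of a lattice $\Lambda_0\subset\CC^2$ with the root lattice of type $A_n$. Then $A$ is the kernel of the sum map on $(\CC^2/\Lambda_0)^{n+1}$, and $Y$ is bimeromorphic to a generalized Kummer variety.

Now let $L_1,\dots,L_n$ be a frame. Let $N_i\subset\widetilde G$ be the subgroup acting trivially on all coordinates except the $i$-th. It contains a reflection, and commutators with $\Lambda$ show that it contains a lattice of full rank in $L_i$. So the minimal resolution of $L_i/N_i$ is a K3 surface $S_i$.

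The finite group $\widehat F=\widetilde G/\prod N_i$ acts symplectically on $\prod S_i$. It is generated by involutions exchanging two factors, and no nontrivial element acts on a single factor only. Choosing $n-1$ such involutions, we identify all $S_i$ with one surface $S$ so that $\Sym_n\subset\widehat F$. The map $S^n/\widehat F\to A/G$ is locally of the form considered in Lemma~\ref{normal}. So all stabilizers of $\widehat F$ on $S^n$ are resolvable.

If $\widehat F=\Sym_n$, then $Y$ is bimeromorphic to the Hilbert scheme $S^{[n]}$. Assume that $\widehat F\ne\Sym_n$. We use the following results of Nikulin \cite{Nik}. A symplectic automorphism of $S$ of finite order has a fixed point. It has 8, 6 or 4 fixed points if its order is 2, 3 or 4 respectively. An abelian group of 16 symplectic automorphisms is $(\ZZ/2)^4$ or $(\ZZ/4)^2$.

\emph{The case $n\ge3$.} Let $F$ be the set of $\delta$ with $(\delta,\delta^{-1},1,\dots,1)\in\widehat F$. The commutator of $(\delta,\delta^{-1},1,\dots)$ and $(\delta',1,\delta'^{-1},\dots)$ acts on one factor only, so it is trivial. Hence $F$ is a nontrivial abelian group, and
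\[
\widehat F=\{(\delta_i)\in F^n\mid\textstyle\prod\delta_i=1\}\rtimes\Sym_n .
\]
If $F_p$ has order $m\ge2$, the stabilizer of $(p,\dots,p)$ is the complex reflection group $G(m,m,n)$. Proposition~\ref{known complex} forces $m=2$ and $n=3$. In particular, $F$ has exponent 2.

If $|F|=2$, take a point of $S^3$ consisting of two distinct fixed points and a general point. If $|F|\ge4$, take a fixed point of $(\delta,\delta',\delta\delta')$, where $\delta\neq\delta'$ are nontrivial. In either case the stabilizer has order 2 and contains no reflection, a contradiction.

\emph{The case $n=2$.} Here $\widehat F=F\rtimes\Sym_2$, and $F$ acts faithfully on each factor. For $\gamma\in F$ write $S^\gamma$ for its fixed set on the first factor. In the stabilizer of a point of $S^2$, all mirrors have order 2. Its intersection with $F$ has index at most 2 and acts freely on the nonzero tangent vectors. By Theorem~\ref{main}, if this intersection is nontrivial, then the stabilizer is dihedral of order 4, 6 or 8, and the intersection is its group of rotations. (The group $Q_8\otimes D_8$ is excluded because it has no element of order 8.)

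Thus all elements of $F$ have order at most 4. Also $F$ contains no $Q_8$. Indeed, the three subgroups of order 4 in $Q_8$ would each fix four of the eight fixed points of its center, so $Q_8$ would have a fixed point on each factor. It follows that all stabilizers of $F$ on $S$ are cyclic.

For $\gamma\ne1$, the centralizer $C(\gamma)\subset F$ is transitive on $S^\gamma$. To see this, let $(p_1,p')$ and $(p_2,p')$ be fixed by $\gamma$. Each is fixed by a reflection $r_i$ that inverts $\gamma$. Then $r_2r_1$ centralizes $\gamma$ and takes $p_1$ to $p_2$. If $\gamma$ had order 3, its centralizer would have even order, giving an element of order 6. So order 3 does not occur.

Suppose that $\gamma$ has order 4. Then $|C(\gamma^2)|=32$, and $C=C(\gamma)$ has order 16 and equals the normalizer of $\langle\gamma\rangle$. Distinct cyclic subgroups of order 4 have disjoint fixed sets, so an involution lies in at most two of them. The involution $\gamma^2$ lies in exactly two, and they are conjugate in $C(\gamma^2)$. As $C$ is normal in $C(\gamma^2)$, both are central in $C$. So $C$ is abelian, and $C\cong(\ZZ/4)^2$.

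Each involution of $C$ already lies in two cyclic subgroups of order 4 inside $C$. Hence all elements of $C(\gamma^2)\setminus C$ are involutions. They therefore invert $C$ and normalize $\langle\gamma\rangle$, a contradiction.

So $F$ has exponent 2, and transitivity gives $F\cong(\ZZ/2)^4$. If $\gamma\neq1$ fixes $(p,p')$, then $p$ and $p'$ lie in one orbit, so $\gamma$ acts in the same way on both factors. Thus $Y$ is bimeromorphic to $S^{[2]}/(\ZZ/2)^4$. This is Fujiki's example. It has a symplectic resolution that is deformation equivalent to the Hilbert square of a K3 surface \cite[Proposition 14.5]{Fuj}; see also \cite{BGMM}. This completes the proof. \qed

\end{document}
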